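\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A (cutoff)}
\newtheorem*{thmB}{Theorem B (loss of information)}
\newtheorem*{thmC}{Theorem C (dimension of the slopes)}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title[Lorenz like flows: cutoff and loss of information]
{Lorenz like flows: optimal mixing time for small balls, cutoff, loss of information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
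We determine how long a measurement of the state of a Lorenz flow stays informative. Let $h$ and $d$ be the entropy and the dimension of the SRB measure, and observe the position at times $0$ and $t$ with precision $r$. As $r\to0$, the total variation distance of the two observations from independence drops abruptly from $1$ to $0$ at
\[
t_*=\frac dh\log\frac1r ,
\]
the earliest time that entropy allows. Their mutual information is $(d\log\frac1r-ht)^++o(\log\frac1r)$, as suggested by the heuristics of Shaw and Farmer. The results hold for the classical Lorenz equations and for every strongly dissipative geometric Lorenz attractor, with no genericity assumption. The main step shows that, for any nonlinear and non-integrable expanding semiflow, the slopes of the unstable curves through a typical point have a distribution of dimension one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

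A chaotic flow forgets its initial condition. A measurement with small error gives a good forecast for some time, and later says nothing that the invariant measure does not already say. How long this takes is the question behind the equations of Lorenz \cite{Lo},
\begin{equation}\label{lorenz}
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z .
\end{equation}

A heuristic answer goes back to Shaw \cite{Sh} and Farmer \cite{Fa}. A measurement with precision $r$ carries about $d\log(1/r)$ units of information, where $d$ is the dimension of the invariant measure. The dynamics consumes information at the rate $h$ given by the entropy. So the measurement should become useless at time $(d/h)\log(1/r)$.

Half of this is a counting argument. At time $t$ the image of a typical ball of radius $r$ is concentrated on about $e^{ht}$ balls of that radius, and $r^{-d}$ are needed to carry the measure. The other half asserts that the image does not pile up on itself, and becomes equidistributed as soon as there is enough of it. In this paper we prove this second half for the Lorenz attractor.

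Galatolo and Pacifico \cite{GP} related correlations, dimension and small balls for Lorenz like flows. They obtained exponential decay of correlations for the Poincar\'e map and a logarithm law for hitting times. Only mixing was then known for the flow \cite{LMP}. Exponential mixing was later proved for an open set of geometric models by Ara\'ujo and Varandas \cite{AV}, and for \eqref{lorenz} by Ara\'ujo and Melbourne \cite{AM16}, building on \cite{Tu,AMV,AM17} and on Dolgopyat's method \cite{Do}. These theorems provide a small unspecified rate. For balls of radius $r$ they give independence after a time $C\log(1/r)$, with an unknown $C$.

The difficulty in finding the true constant lies in the flow direction, which is neither expanded nor contracted. Sums of return times have to equidistribute at scale $r$ when only about $1/r$ itineraries are available. This calls for square root cancellation in the transfer operator. Tsujii obtained such cancellation for contact Anosov flows \cite{Ts10} and for \emph{generic} suspensions of angle multiplying maps \cite{Ts08}. Abrupt convergence at the earliest possible time, called \emph{cutoff}, has been derived from spectral theory for Ramanujan graphs \cite{LP} and hyperbolic manifolds \cite{GK,BM}, and Bordenave and Mathien \cite{BM} ask how far it extends among mixing dynamical systems. The flow \eqref{lorenz} is one specific dissipative system, so none of these methods applies to it.

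\subsection{Statement of results}

By a \emph{Lorenz like flow} we mean a strongly dissipative geometric Lorenz flow $X^t$, as in \cite{AMV,AM16}. The definition is recalled in Section \ref{s:model}. These flows form an open set, which contains \eqref{lorenz} by the computer assisted work of Tucker \cite{Tu}. Let $\mu$ be the SRB measure and $\chi^u>0>-\chi^s$ its nonzero Lyapunov exponents. Its entropy and dimension are
\[
h=\chi^u,\qquad d=2+\chi^u/\chi^s .
\]

Let $x$ have law $\mu$, and let $\xi,\xi'$ be independent of $x$ and of each other, and uniform in the unit ball. The observations $O_0=x+r\xi$ and $O_t=X^t(x)+r'\xi'$ have precisions $r$ and $r'$. The total variation distance between their joint law and the product of their laws is
\[
\beta(r,r',t)=\frac{1}{2|B_r||B_{r'}|}\iint\big|\mu\big(B_r(p)\cap X^{-t}B_{r'}(q)\big)-\mu(B_r(p))\,\mu(B_{r'}(q))\big|\,dp\,dq ,
\]
where $|B_r|$ is the volume of a ball. It lies in $[0,1]$. Put
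\[
t_*=\frac1{\chi^u}\log\frac1r+\frac1{\chi^s}\log\frac1{r'}+\frac1{\chi^u}\log\frac1{\max(r,r')} .
\]

\begin{thmA}
For every Lorenz like flow and every $\eps\in(0,1)$, as $r,r'\to0$,
\[
\inf_{0\le t\le(1-\eps)t_*}\beta(r,r',t)\to1,\qquad \sup_{t\ge(1+\eps)t_*}\beta(r,r',t)\to0 .
\]
In particular, for $r=r'$ the transition takes place at time $(d/h)\log(1/r)$.
\end{thmA}

This is proved in Section \ref{s:cutoff}. The three terms of $t_*$ are the times needed to randomize the unstable, the stable and the flow coordinate. For $r=r'$ their sum is more than twice the Lyapunov time $h^{-1}\log(1/r)$.

Let $Q_r(x)$ be the cube containing $x$ in a grid of mesh $r$. Let $I(r,t)$ be the mutual information of $Q_r(x)$ and $Q_r(X^tx)$. In Section \ref{s:info} we deduce the following.

\begin{thmB}
For every Lorenz like flow, uniformly in $t\ge0$,
\[
I(r,t)=\max\Big(d\log\frac1r-ht,\ 0\Big)+o\Big(\log\frac1r\Big)\qquad(r\to0).
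\]
\end{thmB}

Both theorems rest on a general result about expanding semiflows. Let $F$ be a map of $Y=[0,1]$ with countably many full branches, whose inverses are $\phi_a:Y\to Y_a$. Let $R:Y\to(0,\infty)$ be a roof function, and put $L=\log|F'|$. For a word $w=a_1\dots a_n$ of length $|w|=n$ and a function $\psi$, write
\[
\phi_w=\phi_{a_n}\circ\dots\circ\phi_{a_1},\qquad \psi_w=\sum_{k=1}^n\psi\circ\phi_{a_1\dots a_k}.
\]
Thus $L_w=-\log|\phi_w'|$. Let $\hat R_a=\sup R_a$, and let $|\cdot|_\alpha$ be the H\"older seminorm. We ask that, for some $\alpha,\lambda\in(0,1)$ and $C,\eps_0>0$:

\begin{description}
\item[1.a)] $|\phi_w'|\le C\lambda^{|w|}$ and $|L_a|_\alpha\le C$.
\item[1.b)] $\inf R>0$, $|R_a'|\le C$ and $\sum_a|Y_a|e^{\eps_0\hat R_a}<\infty$.
\item[1.c)] $\phi_a$ is $C^2$, $R_a$ is $C^{1+\alpha}$, and $|1/\phi_a'|+|L_a'|+|R_a'|_\alpha\le Ce^{C\hat R_a}$.
\item[2)] Neither $R$ nor $L$ has the form $\Phi\circ F-\Phi+c$, with $\Phi\in C^1(Y)$ and $c$ constant on each $Y_a$.
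\end{description}

For $R$, condition 2) is the usual non-integrability. For $L$, it says that $F$ is not piecewise affine in a smooth coordinate. Let $m$ be the absolutely continuous invariant probability of $F$. Given $y$, choose its past $\omega=a_1a_2\dots$ at random according to the natural extension of $m$. The limit $D(y,\omega)=\lim_nR'_{a_1\dots a_n}(y)$ is, up to sign, the slope of the corresponding unstable curve of the suspension. Let $\nu_y$ be its law.

\begin{thmC}
Under 1.a)--1.c) and 2), for $m$-almost every $y$ the measure $\nu_y$ is exact dimensional, of dimension one.
\end{thmC}

Nonlinearity cannot be omitted. Take $F(y)=3y\bmod1$ and $R_a(y)=1+c_ay$ with $(c_a)=(0,0,1)$. All the other conditions hold, and $\nu_y$ has dimension $1-\frac23\log2/\log3$.

Theorem C is proved in Section \ref{s:slopes} by means of Hochman's inverse theorem for entropy \cite{Ho}. Playing non-affinity against that theorem is an idea of B\'ar\'any, Hochman and Rapaport \cite{BHR}. The closest results we know are the dichotomies of Ren and Shen \cite{RS} and Ren \cite{Re}, for linear expanding maps and analytic functions. Here we need neither analyticity nor a separation hypothesis: the nonlinearity of $F$ lets us recover a word from a few slopes.

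In Section \ref{s:curves} an $L^2$ estimate in the spirit of \cite{Ts08} turns Theorem C into equidistribution at the optimal time. The appendices check 1.c) and 2) for Lorenz like flows. Our results concern the leading order of the mixing time; we do not estimate the width of the transition.

\section{The geometric Lorenz model}\label{s:model}

We recall what we use about these flows; see \cite[Section 2]{AMV}, \cite[Section 4]{AM16} and \cite{AM17}.

\subsection{The equilibrium and the cross-section}

The vector field $X$ is $C^\infty$ and has a singular hyperbolic attractor $\Lambda$. The attractor contains one equilibrium, with eigenvalues $\lambda_2<\lambda_3<0<-\lambda_3<\lambda_1$. \emph{Strong dissipativity} means that
\begin{equation}\label{sd}
\dv X<0\ \text{ near }\Lambda,\qquad \lambda_1+\lambda_2<\lambda_3 .
\end{equation}
For \eqref{lorenz} we have $\dv X=-41/3$, $\lambda_1+\lambda_2=-11$ and $\lambda_3=-8/3$. Under \eqref{sd}, the strong stable direction extends to an invariant, uniformly contracted $C^{1+\alpha}$ line field $E^s$ on a neighborhood of $\Lambda$.

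There is a $C^{1+\alpha}$ cross-section $\Sigma\cong I\times I$, $I=[-1,1]$, whose vertical segments are strong stable arcs. The return time $t_\Sigma$ depends only on the first coordinate, and the return map acts on this coordinate by a map $T:I\setminus\{0\}\to I$. We have
\[
t_\Sigma(x)=-\lambda_1^{-1}\log|x|+O(1),\qquad T'(x)\asymp|x|^{-\lambda_3/\lambda_1-1}.
\]
Both branches of $T$ are increasing, $T(0^\pm)=\mp1$ and $T(-1)>-1$. The derivatives $(T^n)'$ grow at a uniform exponential rate. Finally, $T$ is \emph{locally eventually onto}: every open interval has an iterate containing $(0,1)$.

\subsection{The induced semiflow}

There is an interval $Y\subset I$, which we identify with $[0,1]$, and an induced map $F=T^\tau:Y\to Y$ with full branches. Its roof is $R=\sum_{j<\tau}t_\Sigma\circ T^j$, and $(F,R)$ satisfies 1.a) and 1.b). On $Y\times I\subset\Sigma$ the flow acts by
\[
X^{R_a(y)}(\phi_ay,z)=(y,G_a(y,z)).
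\]
A composition of $n$ such maps contracts vertical segments by a factor $C\lambda^n$. Conditions 1.a) and 1.b) survive a $C^{1+\alpha}$ change of the coordinate on $I$.

\begin{proposition}\label{p:model}
After such a change of coordinate, $(F,R)$ also satisfies 1.c) and 2), and $|\partial_yG_a|\le Ce^{C\hat R_a}$.
\end{proposition}

The estimates are proved in Appendix I, and condition 2) in Appendix II.

\section{Pasts and the physical measure}\label{s:pasts}

Until Subsection \ref{ss:srb}, and again in Sections \ref{s:slopes} and \ref{s:curves}, $(F,R)$ is any pair satisfying 1.a)--1.c) and 2). Constants $C,c>0$ may change from line to line. ``With high probability'' means with probability tending to one. Asymptotic estimates for random variables are meant in probability, unless stated otherwise.

\subsection{The space of pasts}

The density $\varrho$ of $m$ is $\alpha$-H\"older and positive. Put $p_w=|\phi_w'|\,(\varrho\circ\phi_w)/\varrho$, so that $\sum_{|w|=n}p_w=1$. Summing geometric series gives
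\begin{equation}\label{dist}
|L_w|_\alpha+|\log p_w|_\alpha+|R_w'|\le C,\qquad p_w\asymp|\phi_w'|\asymp|\phi_w(Y)| .
\end{equation}
Let $\omega|n$ be the first $n$ letters of $\omega$, and $\sigma$ the shift. Let $\PP_y$ be the law on sequences with $\PP_y(\omega|n=w)=p_w(y)$. Then
\begin{equation}\label{rn}
\big|\log(d\PP_y/d\PP_{y'})\big|\le C|y-y'|^\alpha .
\end{equation}
The probability $\PP=\int\delta_y\times\PP_y\,dm(y)$ is invariant and ergodic under $S(y,\omega)=(\phi_{a_1}y,\sigma\omega)$, the inverse of the natural extension of $F$. The averages $\chi=\int L\,dm$ and $\bar R=\int R\,dm$ are finite, and almost surely
\[
L_{\omega|n}=\chi n+o(n),\qquad -\log p_{\omega|n}=\chi n+o(n),\qquad R_{\omega|n}=\bar Rn+o(n).
\]
We put $h=\chi/\bar R$.

For a large constant $C$ let $M(\omega)=\sum_k\lambda^ke^{C\hat R_{a_k}}$. It is almost surely finite, since $\hat R_{a_k}=o(k)$. Let $\psi$ be $R$ or $L$. From $\psi_{wv}=\psi_w+\psi_v\circ\phi_w$ and 1.c), we see that $\psi'_{\omega|k}$ converges uniformly to a function $\psi'_\omega$ whenever $M(\omega)<\infty$. Moreover, for $j\le k\le\infty$,
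\begin{equation}\label{tails}
|\psi'_{\omega|k}-\psi'_{\omega|j}|\le C\lambda^jM(\sigma^j\omega),\qquad |R'_{\omega|k}|_\alpha\le CM(\omega).
\end{equation}
The slope $D(y,\omega)=R'_\omega(y)$ is bounded and satisfies
\begin{equation}\label{cocycle}
D(y,w\omega)=R_w'(y)+\phi_w'(y)\,D(\phi_wy,\omega).
\end{equation}

\begin{lemma}\label{l:nondeg}
Let $\psi$ be $R$ or $L$. There are $c>0$ and $j$ such that, for every $y$, the set of pairs $(\omega,\omega')$ satisfying
\[
\inf_Y|\psi'_{\omega|k}-\psi'_{\omega'|k}|\ge c\qquad\text{for all }j\le k\le\infty
\]
has $\PP_y\times\PP_y$-measure at least $c$.
\end{lemma}

\begin{proof}
Let $\omega_*$ be a constant sequence and $\Phi$ a primitive of $\psi'_{\omega_*}$. If $\psi'_{b\omega_*}=\psi'_{\omega_*}$ for all letters $b$, then each $\psi\circ\phi_b+\Phi\circ\phi_b-\Phi$ is constant, contrary to 2). So for some $b$ the two functions differ at every point of an interval. Choose a word $u$ with $\phi_u(Y)$ inside this interval, and put $\omega^1=ub\omega_*$, $\omega^2=u\omega_*$. Then $|\psi'_{\omega^1}-\psi'_{\omega^2}|\ge3c$ on $Y$ for some $c>0$.

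Take $M_0\ge\sup_{i,j}M(\sigma^j\omega^i)$ with $\PP_y(M\le M_0)\ge1/2$ for all $y$. Take $j$ with $C\lambda^jM_0\le c/2$. The sets $\{\omega|j=\omega^i|j,\ M(\sigma^j\omega)\le M_0\}$, $i=1,2$, have $\PP_y$-measure bounded below. By \eqref{tails}, every pair in their product has the required property.
\end{proof}

Let $F_t$ be the suspension semiflow on $Y^R=\{(y,u):0\le u<R(y)\}$, with invariant probability $m^R=(m\times du)/\bar R$. Lemma \ref{l:nondeg} for $R$ gives the condition UNI of \cite{AM16}. Hence the following applies, where $\|\cdot\|$ is the total variation norm.

\begin{theorem}[{\cite[Theorem 2.1]{AM16}}]\label{t:AM}
There are $C,c_*>0$ such that
\[
\Big\|(F_t)_*(v\,m^R)-\Big(\int v\,dm^R\Big)m^R\Big\|\le Ce^{-c_*t}\|v\|_{\alpha,2}.
\]
Here $\|v\|_{\alpha,2}$ is the sum of the sup norms, and of the $\alpha$-H\"older seminorms in $y$, of $v$ and its first two derivatives along the semiflow.
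\end{theorem}

\subsection{The physical measure and its local dimension}\label{ss:srb}

For a Lorenz like flow, put $z_\omega(y)=\lim G_{a_1}(y,G_{a_2}(\phi_{a_1}y,\dots))$. By Proposition \ref{p:model} and the vertical contraction,
\begin{equation}\label{lipz}
|z_\omega(y)-z_\omega(y')|\le CM(\omega)|y-y'| .
\end{equation}
The SRB measure $\mu$ is the image of $(\PP\times du)/\bar R$, restricted to $0\le u<R(y)$, under
\[
\pi(y,\omega,u)=X^u(y,z_\omega(y)).
\]
It is mixing, and $\chi^u=\chi/\bar R=h$.

We shall use that, for $\mu$-almost every $x$,
\begin{equation}\label{dim}
\lim_{r\to0}\frac{\log\mu(B_r(x))}{\log r}=d=2+\frac{h}{\chi^s}.
\end{equation}
For the model of \cite{GP} this is treated in that paper. In general it follows from \cite{LY}, applied to $X^1$. The conditional measures on unstable and strong stable leaves have dimensions $1$ and $h/\chi^s$, and there is one zero exponent. So the upper local dimension is at most $d$ \cite[Theorem F]{LY}. The local projections of $\mu$ along the $C^1$ strong stable foliation are absolutely continuous on surfaces. The lower local dimension is at least the sum of the dimensions of the projection and of the fibres \cite[Lemma 11.3.1]{LY}, which is $d$.

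\section{The dimension of the slopes}\label{s:slopes}

We first show that the dimension $s$ of $\nu_y$ exists. If $s<1$, we show that a word $w$ has no influence on the fine digits of $D(y,w\omega)$ once $\omega$ and the coarse digits are known. The nonlinearity of $F$ will then give a contradiction.

\subsection{Exact dimensionality}

The argument here is that of \cite{Le,FH}.

\begin{lemma}\label{l:exact}
There is $s\in[0,1]$ such that $\log\nu_y(B_\rho(D(y,\omega)))/\log\rho\to s$ as $\rho\to0$, for $\PP$-almost every $(y,\omega)$.
\end{lemma}

\begin{proof}
Let $i_\rho(y,\omega)$ be minus the logarithm of the $\PP_y$-probability of the first letter $a_1$ of $\omega$, given that the slope lies in $B_\rho(D(y,\omega))$. By differentiation of measures on the line, $i_\rho$ converges almost surely as $\rho\to0$, to some $i_0$. The maximal inequality gives
\[
\PP_y\big(a_1=a,\ \sup\nolimits_\rho i_\rho>u\big)\le\min(p_a(y),2e^{-u}).
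\]
Since $-\log p_{a_1}$ is integrable, so is $\sup_\rho i_\rho$.

Put $\rho_n=2\sup|D|\cdot|\phi'_{\omega|n}(y)|$ and $\ell_n=-\log\nu_y(B_{\rho_n}(D))$. Then $\ell_0=0$, and \eqref{cocycle} gives
\[
\ell_n=-\log p_{a_1}(y)-i_{\rho_n}+\ell_{n-1}\circ S .
\]
Iterating and using Maker's ergodic theorem \cite{Ma}, we get $\ell_n/n\to\chi-\EE i_0$. Since $-\frac1n\log\rho_n\to\chi$, the lemma holds with $s=1-\EE i_0/\chi$.
\end{proof}

For a real random variable $U$ write $[U]_t=\lfloor e^tU\rfloor$, and let $H$ denote Shannon entropy. As $D$ is bounded, Lemma \ref{l:exact} implies
\begin{equation}\label{entdim}
H([D]_t\mid y)=st+o(t).
\end{equation}

\subsection{Growth of entropy}

For a large parameter $N$ and a $\sigma$-algebra $\cF$, define the entropy in a window of scales by
\[
W_t(U\mid\cF)=H\big([U]_{t+N}\bigm|[U]_t,\cF\big).
\]
It has the following properties as $N\to\infty$.
\begin{itemize}
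\item[(W1)] It does not increase when $\cF$ is enlarged.
\item[(W2)] It changes by $o(N)$ if $U$ is translated by an $\cF$-measurable amount. The same holds if $U$ is altered by an amount which, with high probability, is at most $e^{-t-N}$.
\item[(W3)] If $c$ is $\cF$-measurable and $\log|c|=-t+o(N)$, then $W_t(cU\mid\cF)=W_0(U\mid\cF)+o(N)$.
\end{itemize}
Indeed, $0\le W_t\le N+O(1)$ under any conditioning, and conditioning on the indicator of an event costs at most $\log2$. Also, if two grids have mesh ratio $e^j$, each cell of one meets at most $e^{|j|}+2$ cells of the other.

We now state the inverse theorem. Let $H_n(\nu)$ be the binary entropy of $\nu$ for the dyadic partition of generation $n$, divided by $n$. A \emph{component} of generation $i$ is the normalized restriction of $\nu$ to a $\nu$-random dyadic interval of that generation, rescaled to $[0,1]$.

\begin{theorem}[{\cite[Theorem 2.7]{Ho}}]\label{t:Ho}
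Given $\eps>0$ and $l\ge1$, there is $\kappa>0$ such that the following holds for large $n$. Let $\nu,\theta$ be probabilities on $[0,1]$ with $H_n(\nu*\theta)<H_n(\nu)+\kappa$. Then there are disjoint sets $I_1,I_2\subset\{1,\dots,n\}$ with $|I_1\cup I_2|>(1-\eps)n$ such that:
\begin{itemize}
\item for $i\in I_1$, the components of $\nu$ of generation $i$ have $H_l>1-\eps$ with probability $>1-\eps$;
\item for $i\in I_2$, the components of $\theta$ of generation $i$ have $H_l<\eps$ with probability $>1-\eps$.
\end{itemize}
\end{theorem}

Rescaling by a power of two, we can use it on any fixed interval. Recall also that $H_n$ equals, up to $O(l/n)$, the mean of $H_l$ over the components of generations $1,\dots,n$ \cite[Lemma 3.4]{Ho}.

\begin{lemma}\label{l:growth}
Suppose $s<1$. For each $\gamma>0$ there is $\kappa>0$ with the following property. Let $z$ be $\cF$-measurable with law $m$. Let $U,V$ be conditionally independent given $\cF$, and let $U$ have conditional law $\nu_z$. Then
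\[
W_0(U+V\mid\cF)\ge sN+\kappa\big(W_0(V\mid\cF)-\gamma N\big)-o(N),
\]
with an error term that does not depend on $\cF$, $z$ or $V$.
\end{lemma}

\begin{proof}
\emph{Entropy of the components.} Let $Q_i$ be the dyadic interval of generation $i$ containing $D$. Let $e_{i,l}$ be the value of $H_l$ on the corresponding component of $\nu_y$. We claim that
\begin{equation}\label{uniform}
\lim_{l\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\EE|e_{i,l}-s|=0 .
\end{equation}
By \eqref{entdim}, the average of $\EE e_{i,l}$ tends to $s$. So it is enough to bound the average of $\EE(s-e_{i,l})^+$.

Let $k_i$ be the first $k$ with $|\phi'_{\omega|k}(y)|\le2^{-i}$. Put $w_i=\omega|k_i$ and $\iota=-\log_2\PP(Q_{i+l}\mid y,w_i,Q_i)$. Concavity of entropy gives $e_{i,l}\ge\EE(\iota/l\mid y,Q_i)$. Given $y$ and $w_i$, there are boundedly many possibilities for $Q_i$, so $\EE(-\log_2\PP(Q_i\mid y,w_i))\le C$. Define
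\[
\Psi_l(y,\omega)=\Big(s+\frac1l\log_2\nu_y\big(B_{2^{-l}|F'(y)|}(D(y,\omega))\big)\Big)^+ .
\]
Then $0\le\Psi_l\le1$, and $\Psi_l\to0$ almost surely by Lemma \ref{l:exact}. Minimality of $k_i$ gives $|\phi_{w_i}'(y)|>2^{-i}/|F'(\phi_{w_i}y)|$. Hence, by \eqref{cocycle},
\[
\EE(s-e_{i,l})^+\le\EE(s-\iota/l)^+\le\EE(\Psi_l\circ S^{k_i})+C/l .
\]
Now $k_i\le Ci$, and a value $k$ is taken by at most $C(1+|L(\phi_{\omega|k}y)|)$ of the $k_i$. By stationarity,
\[
\frac1n\sum_{i=1}^n\EE(\Psi_l\circ S^{k_i})\le C\,\EE\big((1+|L(y)|)\Psi_l\big).
\]
The right side tends to zero as $l\to\infty$, which proves \eqref{uniform}.

\emph{Convolution.} Fix $\eps<\min(\gamma/20,(1-s)/2)$. By \eqref{uniform} and Markov's inequality, we can fix $l$ with the following property. For each large $n$, and all $z$ outside a set of $m$-measure $\eps$, a component of $\nu_z$ of random generation $i\le n$ has $H_l>1-\eps$ with probability less than $\eps$.

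For such $z$, the conclusion of Theorem \ref{t:Ho} forces $|I_1|\le2\eps n$, hence $|I_2|\ge(1-3\eps)n$, hence $H_n(\theta)<6\eps$. Therefore $H_n(\nu_z*\theta)\ge H_n(\nu_z)+\kappa$ whenever $H_n(\theta)\ge6\eps$. For all $z$ and $\theta$, concavity gives $H_n(\nu_z*\theta)\ge H_n(\nu_z)-O(1/n)$.

To conclude, add $[V]_0$ to $\cF$ and translate, so that $V\in[0,1)$. Let $\theta$ be the conditional law of $V$, and take $n=\lfloor N/\log2\rfloor$. The gain $\kappa$ occurs with probability at least $\EE H_n(\theta)-7\eps$. Taking expectations and using \eqref{entdim} proves the lemma.
\end{proof}

\subsection{Proof of Theorem C}

Suppose that $s<1$. Let $n\to\infty$, and put
\[
N'=\tfrac14(1-s)\chi n,\qquad N=\tfrac12\alpha N' .
\]
Let $(y,\omega)$ have law $\PP$, and put $w=\omega|n$ and $z=\phi_wy$. Choose $z_0$ according to $m$ conditioned on the cell $[z]_{N'}$, independently of everything else given this cell. Then $z_0$ has law $m$, and $|z-z_0|^\alpha\le e^{-2N}$. Let $c_0$ be the number obtained from $\phi_w'(y)$ by keeping its sign and rounding $\log|\phi_w'(y)|$ to a multiple of $e^{-N'}$. Let $\cF$ be generated by $(y,z_0,c_0)$.

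\begin{lemma}\label{l:nodigits}
Let $\tilde\omega$ have law $\PP_{z_0}$, and be conditionally independent of $(y,w)$ given $z_0$. Put $\tilde D=D(y,w\tilde\omega)$. For each fixed $A>0$,
\[
H\big([\tilde D]_{An}\bigm|[R_w'(y)]_{\chi n},\cF,\tilde\omega\big)=o(n).
\]
\end{lemma}

\begin{proof}
Fix $j\ge0$. Put $t=\chi n+jN$, $k=\lfloor jN/\chi\rfloor$ and $v=\tilde\omega|k$. By \eqref{rn}, $\tilde\omega$ can be coupled with $\sigma^n\omega$ so that they agree with high probability. So (W2) and \eqref{entdim} give $W_t(\tilde D\mid y)=sN+o(n)$. Define
\[
V=R'_{wv}(y),\qquad c=c_0\,\phi_v'(z_0),\qquad U=D(\phi_vz_0,\sigma^k\tilde\omega).
\]
The factor $c$ is determined by $(\cF,v)$, and $\log|c|=-t+o(n)$. By \eqref{cocycle}, \eqref{dist} and \eqref{tails},
\[
|\tilde D-V-cU|\le C|c|\,(1+M(\sigma^k\tilde\omega))\,e^{-2N},
\]
which is at most $e^{-t-N}$ with high probability.

Given $(\cF,v)$, the variable $V$ depends only on $w$, and $U$ only on $\sigma^k\tilde\omega$. So they are conditionally independent. The conditional law of $U$ is $\nu_{\phi_vz_0}$, and $\phi_vz_0$ has law $m$. Properties (W1)--(W3) and Lemma \ref{l:growth} give
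\begin{align*}
sN+o(n)=W_t(\tilde D\mid y)&\ge W_0(U+V/c\mid\cF,v)-o(n)\\
&\ge sN+\kappa\big(W_t(V\mid\cF,v)-\gamma N\big)-o(n).
\end{align*}
As $\gamma$ is arbitrary, $W_t(V\mid\cF,v)=o(n)$. Conditioning also on the rest of $\tilde\omega$ fixes $cU$. So, by (W1) and (W2), $W_t(\tilde D\mid\cF,\tilde\omega)=o(n)$.

Summing over finitely many $j$ gives $H([\tilde D]_{An}\mid[\tilde D]_{\chi n},\cF,\tilde\omega)=o(n)$. Finally, $\tilde D$ is bounded and $|\tilde D-R_w'(y)|\le e^{-\chi n+o(n)}$. Thus $[\tilde D]_{\chi n}$ has entropy $o(n)$ given $[R_w'(y)]_{\chi n}$.
\end{proof}

\emph{Recovering the word from four slopes.} Fix $B$ with $\lambda^{\alpha B}\le e^{-3\chi}$, and put $k=\lceil Bn\rceil$. Given $z_0$, and independently of $(y,w)$, choose two independent words $v_1,v_2$ of length $k$, with probabilities $p_v(z_0)$. Then choose independent sequences $\omega_{i1},\omega_{i2}$ with law $\PP_{\phi_{v_i}z_0}$, for $i=1,2$. Let $\Xi$ denote all these choices. Lemma \ref{l:nodigits} applies to each of the four slopes $D_{ij}=D(y,wv_i\omega_{ij})$.

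Put $E_i=D(\cdot,\omega_{i1})-D(\cdot,\omega_{i2})$. By \eqref{cocycle},
\[
\Delta_i:=D_{i1}-D_{i2}=\phi_w'(y)\,\phi_{v_i}'(z)\,E_i(\phi_{v_i}z).
\]
By Lemma \ref{l:nondeg}, with probability at least $c^3$,
\begin{equation}\label{event1}
|E_1|\ge c,\qquad |E_2|\ge c,\qquad |L'_{v_1}-L'_{v_2}|\ge c\qquad\text{on }Y .
\end{equation}
With high probability,
\begin{equation}\label{event2}
|E_i|_\alpha\le n,\qquad |\phi_w'(y)\phi_{v_i}'(z)|\ge e^{-2\chi(n+k)},\qquad |\phi_w(Y)|\ge e^{-2\chi n}.
\end{equation}
When both hold, the choice of $k$ gives
\[
\log\Big|\frac{\Delta_2}{\Delta_1}\Big|=(L_{v_1}-L_{v_2})(z)+\log\Big|\frac{E_2(\phi_{v_2}z_0)}{E_1(\phi_{v_1}z_0)}\Big|+O(ne^{-3\chi n}).
\]
Take $A=(2B+6)\chi$. The four integers $[D_{ij}]_{An}$ determine the left side up to $O(e^{-3\chi n})$. The second term on the right is determined by $(z_0,\Xi)$. By the last inequality in \eqref{event1}, these data locate $z$ up to $O(ne^{-3\chi n})$. Now $z\in\phi_w(Y)$, and the intervals $\phi_w(Y)$ with $|w|=n$ have disjoint interiors. So, by \eqref{event2}, at most two words $w$ are possible.

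\emph{Counting.} Given $(y,z_0,\Xi)$, the following hold with high probability.
\begin{itemize}
\item The number $c_0$ takes one of $O(ne^{N'})$ values.
\item The integer $[R_w'(y)]_{\chi n}$ takes one of $e^{s\chi n+o(n)}$ values, by Lemma \ref{l:exact}.
\item Given these, the four integers $[D_{ij}]_{An}$ take one of $e^{o(n)}$ values, by Lemma \ref{l:nodigits} and Markov's inequality.
\end{itemize}
Hence, with probability at least $c^3-o(1)$, the word $w$ belongs to a list of $e^{s\chi n+N'+o(n)}$ words determined by $(y,z_0,\Xi)$. On the other hand, with high probability,
\[
\PP(w\mid y,z_0,\Xi)=\frac{p_w(y)}{\PP([z]_{N'}\mid y)}\le e^{-\chi n+N'+o(n)} .
\]
So $w$ belongs to the list with probability at most $o(1)+e^{-(1-s)\chi n+2N'+o(n)}$, which tends to zero. This contradiction proves that $s=1$. \qed

\section{Equidistribution of thickened curves}\label{s:curves}

Fix $C_0$. Call a pair $(g,\Gamma)$ \emph{admissible} if $g$ is a probability density with respect to $m$ with $|\log g|_\alpha\le C_0$, and $\Gamma:Y\to\RR$ has sup norm and Lipschitz constant at most $C_0$.

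\begin{theorem}\label{t:curves}
Let $(g,\Gamma)$ be admissible. Let $y$ have law $g\,m$, and let $U$ be independent of $y$ and uniform in $[0,1]$. Fix $\eps\in(0,1)$. As $\delta\to0$, the law of $F_{t+\Gamma(y)+\delta U}(y,0)$ tends to $m^R$ in total variation, uniformly in $(g,\Gamma)$ and in $t\ge(1+\eps)h^{-1}\log(1/\delta)$.
\end{theorem}

Since $F_t$ preserves $m^R$ and contracts total variation, we may take
\[
t=(1+\eps)h^{-1}\log(1/\delta).
\]
For $K\in L^1(\RR)$, let $\cT K$ be the image of the signed measure $g(y)K(u-\Gamma(y))\,dm\,du$, restricted to $u\ge-t$, under the map $(y,u)\mapsto F_{t+u}(y,0)$. Then $\|\cT K\|\le\|K\|_1$.

Take a real Schwartz function $\zeta$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\zeta_\rho(u)=\rho^{-1}\zeta(u/\rho)$. If $\rho/\delta\to0$, convolution with $\zeta_\rho$ changes $\delta^{-1}1_{[0,\delta]}$ by $o(1)$ in $L^1$. A translation of the kernel can be absorbed in $\Gamma$. So it suffices to prove that
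\begin{equation}\label{goal}
\|\cT\zeta_{\delta^\theta}-m^R\|\to0\qquad\text{for some fixed }\theta>1 .
\end{equation}

\subsection{Low frequencies}

\begin{lemma}\label{l:low}
The convergence in \eqref{goal} holds with the exponent $\theta_0=\min(1/2,c_*/5h)$.
\end{lemma}

\begin{proof}
Let $\rho=\delta^{\theta_0}$ and $R_0=\inf R$. Multiply $\zeta_\rho$ by a smooth function equal to $1$ near zero and supported in $|u|<R_0/8$. This changes it by $o(1)$ in $L^1$. Using a Lipschitz partition of unity, split $g$ into boundedly many pieces, on the support of each of which $\Gamma$ oscillates by at most $R_0/8$.

After a translation in time, each piece gives a density $v$ supported in $Y\times[R_0/4,3R_0/4]$, with $\|v\|_{\alpha,2}\le C\rho^{-4}$. It is then transported for a time $t+O(1)$. By Theorem \ref{t:AM}, the total error is at most $o(1)+C\rho^{-4}e^{-c_*t}=o(1)$.
\end{proof}

\subsection{High frequencies}

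Choose an integer $k$ so large that $\gamma:=(1+\eps/2)/k\le\alpha\theta_0/3$. Then choose $0<\eta<\gamma$ with $(6k+1)\eta<\eps/2$.

\begin{lemma}\label{l:high}
Let $\theta\in[\theta_0,1+\eta]$ be fixed. Put $\rho=\delta^\theta$ and $K=\zeta_\rho-\zeta_{\rho\delta^{-\eta}}$, and assume $\theta>\eta$. Then $\|\cT K\|\to0$.
\end{lemma}

Starting from Lemma \ref{l:low} and increasing the exponent by $\eta$ finitely many times, this gives \eqref{goal} and so Theorem \ref{t:curves}.

\begin{proof}
We have $\|K\|_1\le C$, $\|K'\|_1+\|K\|_2^2\le C/\rho$ and $\int_{|u|>1}|K|\to0$. The frequencies $b$ of $K$ satisfy
\begin{equation}\label{freq}
\delta^\eta/\rho\le|b|\le2/\rho .
\end{equation}

\emph{Step 1: blocks.} Let $q=\lfloor\gamma\chi^{-1}\log(1/\delta)\rfloor$. On $L^1(m\times du)$ consider
\[
\cL f(y,u)=\sum_{|w|=q}p_w(y)\,f(\phi_wy,u+R_w(y)).
\]
This is the transfer operator of $(x,u)\mapsto(F^qx,u-\sum_{j<q}R(F^jx))$. Put $f_0(y,u)=g(y)K(u-\Gamma(y))$ and $f_i=\cL^if_0$.

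The ratio $t^{-1}\sum_{j<kq}R\circ F^j$ tends in probability to $(1+\eps/2)/(1+\eps)\in(0,1)$. So $k$ blocks carry all but $o(1)$ of the mass of $|f_0|$ into $Y\times[-t,0]$. It follows that
\begin{equation}\label{reduce}
\|\cT K\|\le\|f_k\|_{L^1(Y\times[-t,0])}+o(1).
\end{equation}
Writing $f_i$ as a sum over words and using \eqref{dist}, we also get
\begin{equation}\label{smooth}
\|f_i(y,\cdot)\|_1\le C,\qquad \|f_i(y,\cdot)-f_i(y',\cdot)\|_1\le C\big(|y-y'|^\alpha+|y-y'|/\rho\big).
\end{equation}

\emph{Step 2: good words.} Partition $Y$ into equal intervals $J$ with $\ell/2\le|J|\le\ell$, where $\ell=\rho\delta^{2\eta-\gamma}$. Note that $\ell^\alpha\le\delta^{2\gamma}$. Call a word $w$ of length $q$ \emph{regular} if $\sup|\phi_w'|\le\delta^{\gamma-\eta}$ and $|R_w'|_\alpha\le\delta^{-\eta}$. For regular $w$, put
\[
Z_w(y)=\sum_{v\ \rm regular}p_v(y)\,\frac{\delta^\gamma}{\delta^\gamma+|R_w'(y)-R_v'(y)|}.
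\]
This function varies by a bounded factor on each $J$, since $\delta^{-\eta}\ell^\alpha\le\delta^\gamma$. Call $w$ \emph{good for $J$} if it is regular and $\inf_JZ_w\le\delta^{\gamma-3\eta}$.

We claim that, with high probability, $w=\omega|q$ is good for the interval containing $y$. It is regular with high probability, by the ergodic theorem and \eqref{tails}. For regular $v$, every past beginning with $v$ has slope within $C\delta^{\gamma-\eta}$ of $R_v'(y)$. Hence
\[
Z_w(y)\le C\delta^{-\eta}\int\frac{\delta^\gamma\,d\nu_y(x)}{\delta^\gamma+|D(y,\omega)-x|}.
\]
By Theorem C, almost surely $\nu_y(B_a(D(y,\omega)))\le C(y,\omega)\,a^{1-\eta}$ for all $a>0$. Summing over dyadic values of $a$ gives $Z_w(y)\le C(y,\omega)\,\delta^{\gamma-2\eta}$, and the claim follows.

Let $\cL_0$ be obtained from $\cL$ by keeping, for $y\in J$, only the words good for $J$. Divide $Y$ also into equal \emph{cells}, of length between $\rho\delta^\eta$ and $2\rho\delta^\eta$. Let $\Pi$ average over each cell in the variable $y$, with respect to $m$. By the claim and \eqref{smooth}, $(\cL-\cL_0)f_i$ and $(1-\Pi)f_i$ tend to zero in $L^1$. The operators $\cL$, $\cL_0$ and $\Pi$ are contractions of $L^1$, and $k$ is fixed. A telescoping sum therefore gives
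\begin{equation}\label{approx}
\|f_k-(\cL_0\Pi)^kf_0\|_1\to0 .
\end{equation}

\emph{Step 3: almost orthogonality.} Take the Fourier transform in $u$. At frequency $b$, the operator $\cL_0$ becomes
\[
\cL_{0,b}f(y)=\sum_{w\ \rm good}p_w(y)\,e^{ibR_w(y)}f(\phi_wy).
\]
We show that, if $b$ satisfies \eqref{freq} and $f$ is constant on cells, then
\begin{equation}\label{L2}
\|\cL_{0,b}f\|_2^2\le C\delta^{\gamma-6\eta}\|f\|_2^2 .
\end{equation}
Let $f^*$ be the maximum of $|f|$ over a cell and its two neighbors, so that $\|f^*\|_2\le C\|f\|_2$. Fix $J$, with center $y_J$. For regular $w$, the interval $\phi_w(J)$ has length at most $\rho\delta^\eta$. So $f\circ\phi_w$ has at most one jump on $J$, and $A_w:=\sup_J|f\circ\phi_w|\le f^*(\phi_wy)$ for all $y\in J$.

Expand $\int_J|\cL_{0,b}f|^2dy$ as a sum over pairs $w,v$. In each term, freeze $p_wp_v$ at $y_J$ and replace $R_w-R_v$ by its linearization at $y_J$. Relative to $|J|\,p_wp_v\,A_wA_v$, the error is at most
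\[
C\ell^\alpha+C|b|\delta^{-\eta}\ell^{1+\alpha}\le C\delta^\gamma .
\]
What remains is the integral of an exponential with linear phase against a step function with at most three steps. Put $\Delta=|R_w'(y_J)-R_v'(y_J)|\le C$. Since $|b||J|\ge\delta^{3\eta-\gamma}/2$, the term is bounded by
\[
C|J|\,p_wp_v\,A_wA_v\Big(\min\Big(1,\frac1{|b||J|\Delta}\Big)+\delta^\gamma\Big)\le C\delta^{-3\eta}|J|\,p_wp_v\,(A_w^2+A_v^2)\,\frac{\delta^\gamma}{\delta^\gamma+\Delta}.
\]
Summing over good $w,v$, we obtain
\begin{align*}
\int_J|\cL_{0,b}f|^2dy&\le C\delta^{-3\eta}|J|\sum_{w\ \rm good}p_w(y_J)Z_w(y_J)A_w^2\\
&\le C\delta^{\gamma-6\eta}\int_J\sum_{|w|=q}p_w(y)f^*(\phi_wy)^2\,dm(y).
\end{align*}
Summing over $J$ and using the invariance of $m$ proves \eqref{L2}.

Both $\cL_0$ and $\Pi$ preserve the range of frequencies \eqref{freq}. By Plancherel's theorem,
\[
\|(\cL_0\Pi)^kf_0\|_2^2\le C\delta^{k(\gamma-6\eta)}/\rho\le C\delta^{\eps/2-(6k+1)\eta}.
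\]
This is a positive power of $\delta$, whereas $t=O(\log(1/\delta))$. The lemma follows from \eqref{reduce}, \eqref{approx} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Cutoff for the flow}\label{s:cutoff}

We return to a Lorenz like flow and prove Theorem A. In this section $\rho=\max(r,r')$.

\subsection{Independence after the time $t_*$}

Let $t\ge(1+\eps)t_*$ and $\theta=\eps t_*/10$. Put
\[
\delta=\rho e^{-h\theta},\qquad n=\Big\lceil\frac{\log(1/r)+h\theta}{\chi}\Big\rceil,\qquad t_2=\frac{\log(1/r')}{\chi^s}+\theta .
\]
Let $U$ be uniform in $[0,1]$ and independent of the other variables. Replacing $t$ by $t+\delta U$ changes the law of $(O_0,O_t)$ by at most $C\delta/r'$ in total variation. By invariance of $\mu$, we may instead move the initial point by $X^{-\delta U}$, so the change is also at most $C\delta/r$. It is thus $o(1)$, and we work with the time $t+\delta U$.

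\emph{The first observation.} Write $x=\pi(y,\omega,u)$. Let $w$ be the word of length $n$ with $y\in\phi_w(Y)$, and put $\tilde x_0=\pi(\phi_w(0),\omega,u)$. This point depends only on $(\omega,w,u)$. By \eqref{lipz},
\[
|x-\tilde x_0|\le Ce^{Cu}(1+M(\omega))\,|\phi_w(Y)|\le e^{-\chi n+o(n)}=o(r).
\]

\emph{The second observation.} Put $(y',u')=F_{t-t_2+\delta U}(y,u)$ and $\tilde x_t=X^{u'+t_2}(y',0)$. The point $x'=X^{t-t_2+\delta U}(x)$ has law $\mu$. It lies on the strong stable leaf of $X^{u'}(y',0)$, at bounded distance along the leaf. By bounded distortion along these leaves and the ergodic theorem,
\[
|X^{t_2}(x')-\tilde x_t|\le C\|DX^{t_2}|E^s(x')\|=e^{-\chi^st_2+o(t_2)}=o(r').
\]

The law of the observations is therefore within $o(1)$ of that of $(\tilde x_0+r\xi,\tilde x_t+r'\xi')$. The point $(y',u')$ has law $m^R$. It remains to show that its conditional law given $(\omega,w,u)$ is, with high probability, within $o(1)$ of $m^R$.

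With high probability $u<\inf_{\phi_w(Y)}R$, and then knowing $u$ places no further restriction on $y$. By \eqref{rn} and \eqref{dist}, the conditional law of $\bar y=F^ny$ is then $g\,m$, with $|\log g|_\alpha\le C$. Moreover
\[
(y',u')=F_{t'+\Gamma(\bar y)+\delta U}(\bar y,0),\qquad \Gamma=R_w(0)-R_w,\qquad t'=t-t_2+u-R_w(0),
\]
and $(g,\Gamma)$ is admissible. Since $R_w(0)=\bar Rn+o(n)=h^{-1}\log(1/r)+\theta+o(\theta)$, with high probability
\[
t'\ge\frac1h\log\frac1\rho+7\theta\ge\Big(1+\frac\eps2\Big)\frac1h\log\frac1\delta .
\]
Theorem \ref{t:curves} applies, and so $\beta(r,r',t)\to0$, uniformly in $t\ge(1+\eps)t_*$.

\subsection{Dependence before the time $t_*$}

We need two standard estimates. The first is the counting behind Ruelle's inequality.

\begin{lemma}\label{l:lists}
Fix $A,\eta>0$. For small $\rho$ and $0\le t\le A\log(1/\rho)$, one can assign to each cube $Q$ of the $\rho$-grid a list $\mathcal S_t(Q)$ of at most $e^{ht}\rho^{-\eta}$ cubes, so that
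\[
\mu\{x:Q_\rho(X^tx)\in\mathcal S_t(Q_\rho(x))\}\to1\qquad(\rho\to0),
\]
uniformly in $t$.
\end{lemma}

\begin{proof}
Fix a time $t_0$, and let $n(Q)$ be the number of cubes meeting $X^{t_0}(Q)$. If $\rho$ is small and $x\in Q\cap\Lambda$, then $n(Q)\le N_0(x):=C\prod_i\max(1,\varsigma_i)$. Here the $\varsigma_i$ are the singular values of $DX^{t_0}(x)$, and $C$ is absolute. Choose $t_0$ so large that $t_0^{-1}\int\log N_0\,d\mu<h+\eta/4A$.

Let $k=\lfloor t/t_0\rfloor$, and consider the paths $Q_0=Q,Q_1,\dots,Q_k$ in which $Q_{i+1}$ meets $X^{t_0}(Q_i)$. The weights $\prod_{i<k}n(Q_i)^{-1}$ sum to one. So at most $e^{ht}\rho^{-\eta/2}$ paths have weight at least $e^{-ht}\rho^{\eta/2}$. By the ergodic theorem, the path followed by $x$ is among them with high probability, uniformly in $t$. The remaining time $t-kt_0$ costs a bounded factor.
\end{proof}

\begin{lemma}\label{l:lip}
Let $\eta>0$. For $\mu$-almost every $x$ there is $C(x)<\infty$ such that, for all $x'\in\Lambda$ and $t\ge0$,
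\[
|X^tx-X^tx'|\le C(x)e^{(\chi^u+\eta)t}|x-x'|,\qquad |X^{-t}x-X^{-t}x'|\le C(x)e^{(\chi^s+\eta)t}|x-x'| .
\]
\end{lemma}

\begin{proof}
Let $N_1=2\max(1,\|DX^{t_0}\|)$, with $t_0$ so large that $t_0^{-1}\int\log N_1\,d\mu<\chi^u+\eta$. For small $\delta_0$, the map $X^{t_0}$ multiplies $\min(\delta_0,|x-x'|)$ by at most $N_1(x)$. The ergodic theorem and the boundedness of $\Lambda$ give the first inequality. The second is obtained by reversing time.
\end{proof}

Write $t_*=t^0+(d/h)\log(1/\rho)$. Then $t^0=\log(\rho/r)/\chi^u$ if $r\le r'$, and $t^0=\log(\rho/r')/\chi^s$ otherwise. Given $t\le(1-\eps)t_*$, put $t_1=\min(t,(1-\eps)t^0)$, so that
\[
t-t_1\le(1-\eps)(d/h)\log(1/\rho).
\]
If $r\le r'$, let $a$ be the image under $X^{t_1}$ of a point of $\Lambda$ nearest to $O_0$, and let $b=O_t$. Put $x_1=X^{t_1}x$ and $x_2=X^tx$. If $r>r'$, let $a=O_0$, and let $b$ be the image under $X^{-t_1}$ of a point of $\Lambda$ nearest to $O_t$. Put $x_1=x$ and $x_2=X^{t-t_1}x$.

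In both cases $a$ is a function of $O_0$, $b$ is a function of $O_t$, and $x_2=X^{t-t_1}x_1$. Let $\rho_1=\rho\log(1/\rho)$. By Lemma \ref{l:lip}, with high probability $|a-x_1|\le\rho_1$ and $|b-x_2|\le\rho_1$.

Let $\mathcal E$ be the event that there are cubes $Q$ and $Q'\in\mathcal S_{t-t_1}(Q)$ within distance $\rho_1$ of $a$ and $b$ respectively. By Lemma \ref{l:lists}, $\mathcal E$ holds with high probability under the joint law of the observations.

Under the product law, $a$ and $b$ are with high probability within $\rho_1$ of two independent points $x_1,x_2$ with law $\mu$. The event $\mathcal E$ then confines $x_2$ to at most $C(\log\rho)^6\rho^{-(1-\eps)d-\eta}$ cubes determined by $x_1$. By \eqref{dim}, $\mu(Q_\rho(x_2))\le\rho^{d-\eta}$ with high probability. So $\mathcal E$ has product probability at most $o(1)+C(\log\rho)^6\rho^{\eps d-2\eta}$, which tends to zero if $\eta<\eps d/2$. Hence $\beta(r,r',t)\to1$, uniformly in $t\le(1-\eps)t_*$. This completes the proof of Theorem A. \qed

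\section{The loss of information}\label{s:info}

We prove Theorem B. Write $\ell=\log(1/r)$ and $Q^t=Q_r(X^tx)$. Each $Q^t$ takes $O(r^{-3})$ values. By \eqref{dim}, $H(Q^0)=d\ell+o(\ell)$. By Lemma \ref{l:lists} and stationarity, uniformly for $0\le t\le A\ell$,
\begin{equation}\label{condent}
H(Q^0\mid Q^t)=H(Q^t\mid Q^0)\le ht+o(\ell).
\end{equation}
This gives $I(r,t)\ge\max(d\ell-ht,0)-o(\ell)$ for all $t\ge0$.

Let $t_+=(1+\eps)d\ell/h$, and suppose first that $t\ge t_+$. By Theorem A with $r'=r$, the joint law of $Q_r(O_0)$ and $Q_r(O_t)$ is within $o(1)$ of a product. Both laws live on $O(r^{-6})$ points, so the mutual information of these two cubes is $o(\ell)$. They determine $Q^0$ and $Q^t$ up to boundedly many choices. Hence $I(r,t)=o(\ell)$.

For $t\le t_+$, we use \eqref{condent} again:
\[
I(r,t)\le I(r,t_+)+H(Q^t\mid Q^{t_+})\le h(t_+-t)+o(\ell)=(1+\eps)d\ell-ht+o(\ell).
\]
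As $\eps$ is arbitrary, Theorem B follows. \qed

\section{Appendix I: regularity of the weak stable foliation}

Here we prove the estimates in Proposition \ref{p:model}. Consider a thin flow box around $\Sigma$. In it, let $x$ be the first coordinate of the projection to $\Sigma$ along the flow, and let $\varsigma$ be the flow time from $\Sigma$. Both functions are $C^{1+\alpha}$ and constant on strong stable arcs. Take a $C^\infty$ curve $\gamma$ which crosses the level sets of $x$ transversally. Reparametrize $x$ so that $x\circ\gamma$ is the identity. This is a $C^{1+\alpha}$ change of coordinate on $I$.

\begin{lemma}
The function $x$ is now of class $C^2$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector field spanning $E^s$, on a double cover if necessary. Let $f=X^{t_0}$ and write $Df\,e=J\,e\circ f$. Let $P$ be the orthogonal projection onto $e^\perp$, and let $A=(P\circ f)\,Df|e^\perp$. We claim that, for large $t_0$, on a forward invariant neighborhood of $\Lambda$,
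\begin{equation}\label{bunch}
\|Df\|\ge1,\qquad J\,\|Df\|\max(1,\|A^{-1}\|)\le\tfrac12 .
\end{equation}
The first inequality follows from the expansion of area. For the second, we follow \cite[Lemma 2.2]{AMV}. The logarithms of $J\|Df\|$ and $J\|Df\|\|A^{-1}\|$ are continuous subadditive cocycles over $\Lambda$. For an ergodic measure other than the Dirac mass at the equilibrium, both growth rates equal the integral of $\dv X$. At the equilibrium they are $\lambda_1+\lambda_2$ and $\lambda_1+\lambda_2-\lambda_3$. All these numbers are negative by \eqref{sd}, and \eqref{bunch} follows from the semi-uniform subadditive ergodic theorem \cite{Sc}.

Suppose that a bounded function $u$ satisfies $u=B\,(u\circ f)+g$. Suppose also that $B$ and $g$ are $C^1$, with bounded derivatives, and that $\|B\|\|Df\|\le1/2$. Then
\[
u=\sum_{n\ge0}B\,(B\circ f)\cdots(B\circ f^{n-1})\,(g\circ f^n).
\]
The $n$-th term has $C^1$ norm $O((n+1)2^{-n})$, so $u$ is $C^1$.

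We apply this twice. Let $\kappa=De\,e$, which is orthogonal to $e$. Differentiating $Df\,e=J\,e\circ f$ along $e$ gives
\[
D^2f(e,e)+Df\,\kappa=e(J)\,e\circ f+J^2\,\kappa\circ f .
\]
Projecting onto $e^\perp$ yields $\kappa=J^2A^{-1}(P\circ f)(\kappa\circ f)-A^{-1}(P\circ f)D^2f(e,e)$. Hence $\kappa$ is $C^1$, and then so is $e(J)$. Next, the change of variables formula for the divergence reads
\[
\dv e=J\,(\dv e)\circ f+e(\log J)-e(\log\det Df).
\]
Hence $\dv e$ is $C^1$. Finitely many applications of these two equations extend the conclusion to the flow box.

The $C^1$ form $\vartheta=\det(e,X,\cdot)$ has the same kernel as $dx$. So $dx=\varphi\,\vartheta$ for a continuous function $\varphi$, and $\varphi\circ\gamma=1/\vartheta(\gamma')$ is $C^1$. Let $\Phi^s$ be the flow of $e$. It preserves $x$ and $\varsigma$, so it preserves $X$ modulo $e$. Consequently $(\Phi^s)^*\vartheta=\exp(\int_0^s\dv e\circ\Phi^{s'}ds')\,\vartheta$. Similarly, $X^t$ multiplies $\vartheta$ by $\det DX^t/|DX^te|$. Both factors are $C^1$, and both flows preserve $dx$. So $\varphi(X^t\Phi^s\gamma(u))$ is a $C^1$ function of $(u,s,t)$. These are $C^1$ coordinates on the box, and therefore $dx$ is $C^1$.
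\end{proof}

On the trapping region, the first two derivatives of $X^t$ are bounded by $Ce^{Ct}$. Let $y_0\in Y_a$ and $t=R(y_0)$. For $y\in Y_a$ within $C^{-1}e^{-Ct}$ of $y_0$,
\[
F(y)=x(X^t\gamma(y)),\qquad R(y)=t-\varsigma(X^t(y,z)).
\]
The image of $(y,z)$ in $\Sigma$ is obtained by projecting $X^t(y,z)$ along the flow. Thus $|F'|$, $|F''|$, the local H\"older constant of $R'$ and the derivative of the return map are at most $Ce^{C\hat R_a}$. Chaining these small intervals and composing with $\phi_a$ gives 1.c) and the bound on $\partial_yG_a$.

The same formulas for a single return show that $\psi=t_\Sigma$ and $\psi=\log T'$ are $C^1$ on $I\setminus\{0\}$, with
\begin{equation}\label{crude}
\log^+|\psi'|\le C(1+t_\Sigma).
\end{equation}

\section{Appendix II: non-integrability and nonlinearity}

We prove condition 2). Using the equilibrium to exclude a cohomological equation goes back to \cite{LMP,AMV}, where the case of the roof is treated. The following argument covers $R$ and $L$ at once.

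Let $\psi$ be $t_\Sigma$ or $\log T'$. In both cases $\psi(x)\to\infty$ as $x\to0$, and the induced function $\sum_{j<\tau}\psi\circ T^j$ is $R$ or $L$ respectively. Suppose that it equals $\Phi\circ F-\Phi+c$, as in 2).

Let $m_T$ be the $T$-invariant probability obtained from $m$, and $\hat m$ its natural extension, on backward orbits $\hat x=(x_0,x_{-1},\dots)$. Since $t_\Sigma$ is $m_T$-integrable, \eqref{crude} shows that
\[
\cD(\hat x)=\sum_{n\ge1}\frac{\psi'(x_{-n})}{(T^n)'(x_{-n})}
\]
converges almost surely. With $\hat T$ the extension of $T$,
\begin{equation}\label{eqD}
\cD(\hat T\hat x)\,T'(x_0)=\cD(\hat x)+\psi'(x_0).
\end{equation}

\emph{The value $\cD(\hat x)$ depends only on $x_0$.} The measure $\hat m$ is a factor of the natural extension of the tower over $F$. If $\hat x$ comes from the base of the tower, the series telescopes along the returns to $Y$, and $\cD(\hat x)=\Phi'(x_0)$. If it comes from level $j$, then $\cD(\hat x)$ is determined by $j$ and $x_{-j}$, through \eqref{eqD}. So the conditional law of $\cD$ given $x_0$ is purely atomic.

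Let $q(\hat x)>0$ be the conditional mass of the atom $\cD(\hat x)$. By martingale convergence, the conditional probability of this value given $x_{-n}$ tends to $1$ almost surely. By \eqref{eqD}, that conditional probability is $q(\hat T^{-n}\hat x)$. Invariance of $\hat m$ forces $q=1$. Thus $\cD=\cD(x_0)$ almost surely, and $\cD=\Phi'$ almost everywhere on $Y$.

\emph{The contradiction.} Call a point of $(-1,1)$ \emph{tame} if, on some neighborhood of it, Lebesgue measure is absolutely continuous with respect to $m_T$ and $\cD$ is essentially bounded. Interior points of $Y$ are tame. By \eqref{eqD}, the image of a nonzero tame point is tame. By expansion, some interior point of $Y$ is eventually mapped to $0$, so $0$ is tame. Since $T$ is locally eventually onto, every point of $[0,1)$ is tame.

Put $c_1=T(0^+)=-1$, and $c_{j+1}=T(c_j)$ as long as $c_j<0$. This sequence increases. It cannot converge in $[-1,0]$, because $T$ is expanding and $T(0^-)=1$. So there is a first $k$ with $c_k\in[0,1)$.

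For small $\eps$, the map $T^k$ sends $(0,\eps)$ diffeomorphically onto a right neighborhood of $c_k$. Almost everywhere on $(0,\eps)$,
\[
\Big(\sum_{j<k}\psi\circ T^j\Big)'=(\cD\circ T^k)\,(T^k)'-\cD .
\]
The right side is integrable, since $0$ and $c_k$ are tame. So the sum on the left is bounded on $(0,\eps)$. But its terms with $j\ge1$ are bounded, while $\psi(x)\to\infty$ as $x\to0^+$. This contradiction proves 2), and completes the proof of Proposition \ref{p:model}. \qed

\end{document}
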